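\documentclass{amsart}

\usepackage{amsmath,amssymb}

\title[Type II Calkin algebras]{On recovering a type $II_\infty$ factor and its spectral flow from the Calkin algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Mul}{\mathcal{M}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
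\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\id}{\mathrm{id}}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\section{Introduction}

The spectral flow of a closed path of self-adjoint Fredholm operators on $l_2$ (\cite{APS}) is unchanged by compact perturbations. It is therefore an invariant of a loop in the Calkin algebra, and it identifies the fundamental group of the space of nontrivial projections of that algebra with $\mathbb{Z}$ (\cite{AS}, \cite{APS}). This theory has a real-valued counterpart. Let $M$ be a type $II_\infty$ factor with separable predual, let $\K_M$ be the norm-closed ideal generated by its finite projections, and let $\C(M) =_{df} M/\K_M$ be the \emph{Calkin algebra of $M$}. Breuer constructed a real-valued Fredholm index in this setting (\cite{Breuer}). Perera and Phillips constructed a real-valued spectral flow (\cite{Perera}, \cite{Phillips}), which gives an isomorphism
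\begin{equation} \label{equ:SFIso}
\pi_1\big(Proj(\C(M)) \setminus \{0,1\}\big) \cong \R .
\end{equation}
Ng, Sutradhar and Wang took the type $II_\infty$ case as the model for their Spectral Flow Isomorphism Theorem, which holds for the multiplier algebra of every separable stable C*-algebra (\cite{NSW}; see also \cite{BCDR} for real Hilbert modules).

The group on the left of (\ref{equ:SFIso}) is defined from the C*-algebra $\C(M)$ alone. The isomorphism is not, since it uses the trace on the very ideal that has been divided out. It is thus natural to ask whether $\C(M)$ remembers the direction and the size of spectral flow, and indeed whether it remembers $M$. In this paper we answer both questions. For type $II_\infty$ factors with separable preduals, we prove that
\begin{equation} \label{equ:Main}
\C(M_1) \cong \C(M_2) \quad \makebox{if and only if} \quad M_1 \cong M_2 .
\end{equation}
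More precisely, every *-isomorphism $\alpha : \C(M_1) \rightarrow \C(M_2)$ multiplies spectral flow by a constant $\lambda > 0$, and there is a *-isomorphism $\theta : M_1 \rightarrow M_2$ which multiplies the trace by the same constant. We call this the Reconstruction Theorem (Theorem \ref{thm:Reconstruction}). It requires no set-theoretic hypothesis, and no assumption that $\alpha$ has a lifting of any kind.

We now review some of the history of such questions. Sakai asked whether a nonunital simple C*-algebra is determined by its corona algebra (\cite{Sakai}), and Elliott treated the case of matroid algebras (\cite{ElliottMatroid}). Since $M$ is the multiplier algebra of $\K_M$, statement (\ref{equ:Main}) is a positive answer for the ideals $\K_M$. Brown, Douglas and Fillmore asked whether the Calkin algebra of $l_2$ has outer automorphisms, and whether an automorphism can reverse the Fredholm index (\cite{BDF}). Phillips and Weaver constructed outer automorphisms from the Continuum Hypothesis (\cite{PW}), while Farah showed that there are none under the Open Colouring Axiom (\cite{FarahInner}). Much of the later work on the rigidity of corona algebras uses forcing axioms to lift a given isomorphism (e.g., see \cite{Vignati} and the survey \cite{FGVV}). Without such axioms, Farah used property (T) to distinguish the Calkin algebra of $l_2$ from certain other coronas (\cite{FarahT}), and Farah and Szab\'o showed that stable coronas detect tensorial absorption of strongly self-absorbing algebras (\cite{FS}). We know of no earlier classification of the algebras $\C(M)$, under any axioms.

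The usual invariants are of no help here. Every $\C(M)$ is simple and purely infinite, with $K_0 = 0$ and $K_1 \cong \R$. A priori, an automorphism might even act on $K_1$ by a discontinuous additive map. Moreover, other massive quotients attached to a factor do forget it. Under the Continuum Hypothesis, every $II_1$ factor with separable predual shares its ultrapower with continuum many nonisomorphic ones (\cite{FHS}).

In Section \ref{sec:Prelim}, we fix notation for the index and for spectral flow.

In Section \ref{sec:Mult}, we prove the main estimate. We label a sequence of orthogonal projections of trace one by pairwise inequivalent finite dimensional irreducible representations of $SL_3(\mathbb{Z})$. An inequality of Bessel type (Proposition \ref{prop:Bessel}) shows that a finite projection can carry only a finite total amount of these labels, even approximately. Hence the labels survive the passage to $\C(M)$. The use of Kazhdan projections to detect multiplicities modulo the compact operators goes back to Wassermann (\cite{Wassermann}; see also \cite{HLS} and \cite{MT}). We also use the argument of Rosenblatt and Margulis for the uniqueness of invariant means (\cite{Rosenblatt}, \cite{Margulis}).

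In Section \ref{sec:Scaling}, we combine this estimate with an index computation. We show that every unital *-homomorphism $\C(M_1) \rightarrow \C(M_2)$ multiplies spectral flow by a constant $\lambda \geq 0$ (Theorem \ref{thm:Scaling}). In particular, the type $II$ version of the index reversal question of \cite{BDF} has a negative answer. When $\lambda > 0$, we also show that the homomorphism transports sequences of finite projections, although each term of such a sequence is zero in the Calkin algebra (Theorem \ref{thm:Transport}).

In Section \ref{sec:Reconstruction}, we prove the Reconstruction Theorem. The last step adapts Gabe's intertwining through reparametrizations (\cite{Gabe}) and Elliott's approximate intertwining (\cite{ElliottTowards}) to the trace norm. It follows that the constants by which automorphisms of $\C(M)$ rescale spectral flow form exactly the Murray--von Neumann fundamental group (Corollary \ref{cor:Fundamental}). We then show that $\theta$ can be chosen functorially in $\alpha$, up to approximately inner automorphisms (Theorem \ref{thm:Companion}). Finally, we apply the theorem to a class of the corona algebras studied in \cite{NSW} (Theorem \ref{thm:Corona}).

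The Appendix contains three elementary lemmas. The reader is assumed to know basic operator K theory and the comparison theory of projections in a factor.

\section{Spectral flow in the Calkin algebra of a factor} \label{sec:Prelim}

Throughout this paper, $M$, $M_1$ and $M_2$ are type $II_\infty$ factors with separable preduals. Each comes with a fixed faithful normal semifinite trace $\Tr$, with associated norms $\| \cdot \|_1$ and $\| \cdot \|_2$. We write $\Tr_k$ for the unnormalized trace on $\M_k$, and $\epsilon_{ij}$ for the standard matrix units. The quotient map $M \rightarrow \C(M)$ and its matrix amplifications are all denoted by $\pi$. The indicator function of an interval $I$ is denoted by $1_I$.

\subsection{The index and spectral flow}

An element $x \in M$ lies in $\K_M$ exactly when $1_{(\epsilon, \infty)}(|x|)$ is a finite projection for every $\epsilon > 0$. In particular, $x \in \K_M$ if $\| x \|_2 < \infty$. The finite projections form an increasing approximate unit for $\K_M$.

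An operator $X \in M \otimes \M_k$ is \emph{Fredholm} if $\pi(X)$ is invertible. Its index is
$$\Ind(X) =_{df} (\Tr \otimes \Tr_k)\big(1_{\{0\}}(X^*X)\big) - (\Tr \otimes \Tr_k)\big(1_{\{0\}}(XX^*)\big)$$
(\cite{Breuer}). It depends only on $\pi(X)$. It is the boundary map $K_1(\C(M)) \rightarrow K_0(\K_M) = \R$, which is an isomorphism because $K_*(M) = 0$. If $\pi(X)$ is unitary, then the polar decomposition of $X$ gives
\begin{equation} \label{equ:IndexFormula}
\Ind(X) = (\Tr \otimes \Tr_k)\big(1_{[0,1/2]}(X^*X)\big) - (\Tr \otimes \Tr_k)\big(1_{[0,1/2]}(XX^*)\big),
\end{equation}
and both projections in this formula are finite.

For a unital *-homomorphism $\alpha : \C(M_1) \rightarrow \C(M_2)$, we let $\alpha_* : \R \rightarrow \R$ be the additive map induced on $K_1$. Thus $\Ind((\alpha \otimes \id)(u)) = \alpha_*(\Ind(u))$ for every unitary $u \in \C(M_1) \otimes \M_k$.

\begin{df} \label{df:SF}
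Let $\{ e_t \}_{t \in [0,1]}$ be a norm-continuous loop of projections in $\C(M)$. Choose a norm-continuous path of unitaries $u_t \in \C(M)$ with $u_0 = 1$ and $e_t = u_t e_0 u_t^*$. The \emph{spectral flow} of the loop is
$$Sf(\{ e_t \}) =_{df} \Ind(e_0 u_1 e_0 + 1 - e_0) \in \R .$$
The spectral flow of a loop $\{ A_t \}$ of self-adjoint Fredholm operators in $M$ is that of $\{ 1_{[0,\infty)}(\pi(A_t)) \}$.
\end{df}

Two choices of $\{ u_t \}$ differ by a path of unitaries which commute with $e_0$ and which starts at $1$, so $Sf$ is well-defined. Up to the choice of orientation, this is the usual spectral flow of a loop (see \cite{Perera}, \cite{Phillips}, and \cite{NSW} Section 5). It is immediate that
\begin{equation} \label{equ:SFNatural}
Sf(\{ \alpha(e_t) \}) = \alpha_*\big(Sf(\{ e_t \})\big).
\end{equation}

\subsection{Frames}

For a $II_1$ factor $N$, let
$$N_\infty =_{df} l_\infty(N) / \{ \{ a_n \} : \| a_n \|_2 \rightarrow 0 \}.$$
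This is a C*-algebra which contains $N$ as the constant sequences. A contraction $c \in N$ can be written as $c = u|c|$ with $u$ unitary, and then $\| c - u \|_2^2 \leq \| 1 \|_2^2 - \| c \|_2^2$. In particular, every unitary of $N_\infty$ is represented by a sequence of unitaries.

\begin{df} \label{df:Frame}
Let $p \in M$ be a nonzero finite projection. A \emph{frame over $p$} is a sequence $v = \{ v_n \}$ of partial isometries in $M$ such that $v_n^* v_n = p$ for all $n$ and the projections $v_n v_n^*$ are pairwise orthogonal.
\end{df}

For every finite projection $e$, we have $\sum_n \| e v_n \|_2^2 \leq \Tr(e)$. Hence
\begin{equation} \label{equ:FrameEscapes}
\| x v_n \|_2 \rightarrow 0 \quad \makebox{for all } x \in \K_M .
\end{equation}
A frame therefore defines a unital completely positive map
$$E_v : \C(M) \rightarrow (pMp)_\infty : \pi(x) \mapsto \{ v_n^* x v_n \}.$$

\section{Multiplicities of approximate representations} \label{sec:Mult}

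\textbf{The following notation is fixed for Sections \ref{sec:Mult} and \ref{sec:Scaling}.}

Let $G =_{df} SL_3(\mathbb{Z})$, and let $S$ be a finite symmetric generating set. By Kazhdan's property (T) (see \cite{BHV}), there is $\kappa \in (0,1]$ with the following property. For every unitary representation $u$ of $G$, the operator $|S|^{-1} \sum_{s \in S} u(s)$ has spectrum in $[-1, 1-\kappa] \cup \{ 1 \}$, and its eigenspace for $1$ is the space of invariant vectors. Let $f : \R \rightarrow [0,1]$ be a continuous function which vanishes on $(-\infty, 1 - \kappa/4]$ and satisfies $f(1) = 1$. Applying $f$ to the above operator gives the projection onto the invariant vectors, which is called the \emph{Kazhdan projection} of $u$.

Since $G$ has arbitrarily large finite quotients, we can fix pairwise inequivalent irreducible unitary representations $\sigma_n : G \rightarrow U(k_n)$, $n \in \N$. Let $\overline{\sigma}_n$ be the entrywise complex conjugate of $\sigma_n$. On $M \otimes \M_{k_n}$ we use the weighted trace
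$$\mu_n =_{df} k_n \cdot (\Tr \otimes \Tr_{k_n}).$$
For a family $U = \{ U_s \}_{s \in S}$ of contractions in $M$, let
$$h_n(U) =_{df} \operatorname{Re} \Big( \frac{1}{|S|} \sum_{s \in S} U_s \otimes \overline{\sigma}_n(s) \Big) \in M \otimes \M_{k_n}.$$
If $U$ comes from a representation of $G$ in $M$, then $\mu_n(f(h_n(U)))$ is the trace of its $\sigma_n$-isotypic projection. This section shows that these numbers still make sense, asymptotically, for a representation in $\C(M)$.

\subsection{Labelled projections}

\begin{df} \label{df:Labelling}
Let $I \subseteq \N$, and let $\{ p_n \}_{n \in I}$ be pairwise orthogonal nonzero finite projections in $M$, with sum $P$. A \emph{labelling} of this family is a choice, for each $n \in I$, of matrix units $\{ e^n_{ij} \}_{i,j \leq k_n}$ in $M$ with $\sum_i e^n_{ii} = p_n$. For $g \in G$ and $x \in PMP$, we then put
$$\rho(g) =_{df} \sum_{n,i,j} \sigma_n(g)_{ij} \, e^n_{ij} \quad \makebox{and} \quad \E(x) =_{df} \sum_{n,i,j} \frac{1}{k_n} e^n_{ji} \, x \, e^n_{ij}.$$
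\end{df}

Labellings always exist, because $M$ has type $II$. The map $\rho$ is a unitary representation of $G$ in $PMP$. Since the $\sigma_n$ are irreducible and inequivalent, $\rho(G)$ generates the same von Neumann algebra as the $e^n_{ij}$. So $\E$ is the trace-preserving conditional expectation onto $\rho(G)' \cap PMP$. It extends to the orthogonal projection of $L^2(PMP)$ onto the $\Ad \rho$-invariant vectors. By the choice of $\kappa$, for all $y \in L^2(PMP)$,
\begin{equation} \label{equ:Gap}
\frac{1}{|S|} \sum_{s \in S} \langle \rho(s) y \rho(s)^*, y \rangle \leq \| y \|_2^2 - \kappa \| y - \E(y) \|_2^2 .
\end{equation}

The first lemma is the noncommutative form of the argument in \cite{Rosenblatt} and \cite{Margulis}.

\begin{lem} \label{lem:InvariantStates}
Let $\phi$ be a state on $PMP$, not necessarily normal, which is invariant under $\Ad \rho(s)$ for all $s \in S$. Then $\phi = \phi \circ \E$.
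\end{lem}

\begin{proof}
Choose a net of normal states $\phi_i$ converging weak* to $\phi$. Then $\phi_i \circ \Ad \rho(s) - \phi_i \rightarrow 0$ weakly in the predual, for all $s \in S$. After passing to convex combinations, we may assume that this convergence is in norm. Write $\phi_i(x) = \Tr(y_i x y_i)$, where $y_i \in L^2(PMP)$ is a positive unit vector. By the Powers--St{\o}rmer inequality, $\| \rho(s) y_i \rho(s)^* - y_i \|_2 \rightarrow 0$. By (\ref{equ:Gap}), $\| y_i - \E(y_i) \|_2 \rightarrow 0$. Hence $\phi$ is the weak* limit of the functionals $x \mapsto \Tr(\E(y_i) x \E(y_i))$. Each of these is unchanged by composition with $\E$.
\end{proof}

\subsection{An inequality of Bessel type}

The next lemma assumes no relations among the $U_s$.

\begin{lem} \label{lem:MainEstimate}
Let $U = \{ U_s \}_{s \in S}$ be contractions in $M$. Let $I \subset \N$ be finite, and let $R_n \in M \otimes \M_{k_n}$ be a finite projection for each $n \in I$. Put
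$$t =_{df} \sum_{n \in I} \mu_n(R_n) \quad \makebox{and} \quad z =_{df} \sum_{n \in I} k_n (\id \otimes \Tr_{k_n})(R_n) \in M_+ ,$$
so that $\Tr(z) = t$. Suppose that $\delta \in [0,1]$ and $\sum_{n \in I} \mu_n(R_n h_n(U)) \geq (1 - \delta) t$.

Then the support projection of $z$ has trace at most $t$, and
$$\Tr(z^{1/2}) \geq (1 - 2\delta/\kappa) \, t .$$
\end{lem}

\begin{proof}
We may assume that every $R_n$ is nonzero. Choose pairwise orthogonal projections $p_n \in M$ with $\Tr(p_n) = \mu_n(R_n)$, and label them as in Definition \ref{df:Labelling}. Then $\Tr(P) = t$. The projections $e^n_{11} \otimes \epsilon_{11}$ and $R_n$ have the same trace, so they are equivalent in the factor $M \otimes \M_{k_n}$. Hence there are $v_{n,1}, \dots, v_{n,k_n} \in M e^n_{11}$ such that
$$\sum_i v_{n,i}^* v_{n,i} = e^n_{11} \quad \makebox{and} \quad R_n = \sum_{i,j} v_{n,i} v_{n,j}^* \otimes \epsilon_{ij}.$$
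Let $X =_{df} \sum_{n,i} \sqrt{k_n} \, v_{n,i} e^n_{1i} \in MP$. Multiplying out, we find that
$$XX^* = z, \qquad \E(X^*X) = P, \qquad X \rho(s)^* X^* = \sum_{n,i,j} k_n \overline{\sigma}_n(s)_{ji} \, v_{n,i} v_{n,j}^* .$$
The first identity shows that the support of $z$ is subequivalent to $P$. The third gives
\begin{equation} \label{equ:Overlap}
\Tr(U_s X \rho(s)^* X^*) = \sum_{n \in I} \mu_n\big(R_n (U_s \otimes \overline{\sigma}_n(s))\big).
\end{equation}

Let $X = wy$ be the polar decomposition, with $y = |X|$. Then $\| y \|_2^2 = t$ and $\Tr(y) = \Tr(z^{1/2})$. For a contraction $c$, we have $\| y^{1/2} c y^{1/2} \|_2^2 = \Tr(c^* y c y) \leq t$. So by the Cauchy--Schwarz inequality,
\begin{align*}
|\Tr(U_s X \rho(s)^* X^*)| &= \big| \Tr\big( (y^{1/2} w^* U_s w y^{1/2}) (y^{1/2} \rho(s)^* y^{1/2}) \big) \big| \\
&\leq t^{1/2} \, \langle \rho(s) y \rho(s)^*, y \rangle^{1/2}.
\end{align*}
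Average over $s \in S$. Using (\ref{equ:Overlap}), the hypothesis, concavity of the square root, and (\ref{equ:Gap}), we obtain
$$(1 - \delta)^2 t \leq \frac{1}{|S|} \sum_{s \in S} \langle \rho(s) y \rho(s)^*, y \rangle \leq t - \kappa \big(t - \| \E(y) \|_2^2\big).$$
Thus $\| \E(y) \|_2^2 \geq (1 - 2\delta/\kappa) t$. Finally, $\E(y)^2 \leq \E(y^2) = P$, so $\E(y)$ is a positive contraction. Therefore
$$\| \E(y) \|_2^2 \leq \Tr(\E(y)) = \Tr(y) = \Tr(z^{1/2}).$$
\end{proof}

\begin{prop} \label{prop:Bessel}
Let $U = \{ U_s \}_{s \in S}$ be contractions in $M$, and let $e \in M$ be a finite projection. Then
$$\sum_{n=1}^{\infty} \mu_n \Big( 1_{(1 - \kappa/4, \infty)} \big( (e \otimes 1) h_n(U) (e \otimes 1) \big) \Big) \leq 4 \Tr(e).$$
\end{prop}

\begin{proof}
Let $R_n \leq e \otimes 1$ be the $n$th spectral projection in the sum. For any finite $I \subset \N$, Lemma \ref{lem:MainEstimate} applies with $\delta = \kappa/4$. Since $z \in eMe$, we get
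$$t/2 \leq \Tr(z^{1/2}) \leq \Tr(e)^{1/2} \, t^{1/2}.$$
Hence $t \leq 4 \Tr(e)$.
\end{proof}

\subsection{Lifting the Kazhdan projection}

\begin{df} \label{df:SequenceAlgebra}
Let $\I$ be the set of bounded sequences $\{ X_n \} \in \prod_n M \otimes \M_{k_n}$ such that
$$\mu_n\big(1_{(\epsilon, \infty)}(|X_n|)\big) \rightarrow 0 \quad \makebox{for every } \epsilon > 0 .$$
This is a closed ideal (Lemma \ref{lem:IdealI}). We put $\Q =_{df} (\prod_n M \otimes \M_{k_n}) / \I$.
\end{df}

For $x \in M$, we also write $x$ for the class of $\{ x \otimes 1 \}$ in $\Q$. For $g \in G$, we write $\overline{\sigma}(g)$ for the class of $\{ 1 \otimes \overline{\sigma}_n(g) \}$, which commutes with $M$. Let $\A \subseteq \Q$ be the C*-algebra generated by $M$ and $\overline{\sigma}(G)$. Let $\J$ be the closed linear span of $\K_M \overline{\sigma}(G)$. This is an ideal of $\A$, and the finite projections of $M$ form an approximate unit for it. Let
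$$\J^\perp =_{df} \{ a \in \A : a \J = 0 \}.$$
This is also an ideal of $\A$, and $\J \cap \J^\perp = 0$. Hence \emph{an identity between elements of $\J^\perp$ holds as soon as it holds modulo $\J$}.

\begin{prop} \label{prop:KazhdanLift}
Let $\rho'$ be a unitary representation of $G$ in $\C(M)$, and let $U_s \in M$ be a contractive lift of $\rho'(s)$ for each $s \in S$. Let $h \in \A$ be the class of $\{ h_n(U) \}$, and let $F =_{df} f(h)$.
Then the following statements hold:
\begin{enumerate}
\item $F$ is a projection in $\J^\perp$.
\item $U_s \overline{\sigma}(s) F = F$ for all $s \in S$, and $hF = F$.
\item If $\pi(x)$ commutes with $\rho'(G)$, then $x$ commutes with $F$. The formula $\pi(x) \mapsto xF$ defines a unital *-homomorphism $\rho'(G)' \cap \C(M) \rightarrow F \A F$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop:Bessel}, for every finite projection $e \in M$, we have $ehe \leq 1 - \kappa/4$ in $\Q$. Represent $\J$ faithfully and nondegenerately, and extend the representation to $\A$. The finite projections converge strongly to the identity in this representation. So the image of $h$ is at most $1 - \kappa/4$, and the image of $F$ is zero. This means that $F \in \J^\perp$.

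There is a canonical unital *-homomorphism $\C(M) \rightarrow \A/\J$, and $g \mapsto \rho'(g) \overline{\sigma}(g)$ is a unitary representation of $G$ in $\A/\J$. The image of $F$ in $\A/\J$ is the Kazhdan projection of this representation. Therefore the identities
$$F^2 = F, \qquad U_s \overline{\sigma}(s) F = F, \qquad hF = F, \qquad xF = Fx$$
all hold modulo $\J$. They are identities between elements of $\J^\perp$, so they hold in $\A$. Since $\K_M F = 0$, the map in (3) is well-defined.
\end{proof}

\section{The effect of a homomorphism on spectral flow} \label{sec:Scaling}

\textbf{Throughout this section, $\alpha : \C(M_1) \rightarrow \C(M_2)$ is a unital *-homomorphism, and $\{ p_n \}_{n \in \N}$ is a sequence of pairwise orthogonal projections of trace one in $M_1$, whose sum $P$ has infinite complement.}

For $x \in M_1$, we write $\widetilde{x} \in M_2$ for a lift of $\alpha(\pi(x))$ with $\| \widetilde{x} \| \leq \| x \|$. We label $\{ p_n \}$ as in Definition \ref{df:Labelling}, obtaining $e^n_{ij}$, $\rho$ and $\E$. Let $C =_{df} \rho(G)' \cap P M_1 P$.

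All infinite projections of $M_1$ are equivalent. So there is an isometry $V \in M_1$ with $1 - VV^* = P$ and $\sum_{j \geq 0} V^j P V^{*j} = 1$. For $x \in P M_1 P$, let
$$x^\infty =_{df} \sum_{j \geq 0} V^j x V^{*j}$$
be its infinite repeat. The map $x \mapsto x^\infty$ is a unital normal *-homomorphism into $M_1$. Its range commutes with $V$ and $V^*$, and $x^\infty P = x$.

Let $\rho^\infty(g) =_{df} \rho(g)^\infty$. We apply Proposition \ref{prop:KazhdanLift}, in $M_2$, to the representation $\rho' =_{df} \alpha \circ \pi \circ \rho^\infty$. We keep the notation $U_s$, $h$ and $F$ from there. We obtain a unital *-homomorphism
$$\Lambda : \rho^\infty(G)' \cap M_1 \rightarrow F \A F : x \mapsto \widetilde{x} F .$$
Its domain contains $V$, as well as $c$ and $c^\infty$ for all $c \in C$.

\subsection{An index computation}

\begin{lem} \label{lem:IndexComputation}
Let $c \in C$ be a projection, and let $\{ R_n \}$ be a sequence of projections which represents $\Lambda(c)$. Then
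$$\mu_n(R_n) - \alpha_*(\Tr(c p_n)) \rightarrow 0 .$$
\end{lem}

\begin{proof}
The element $W =_{df} V c^\infty + 1 - c^\infty$ is an isometry which commutes with $\rho^\infty(G)$, and $1 - WW^* = c$. By Schur's lemma, the Kazhdan projection of $\rho^\infty \otimes \overline{\sigma}_n$ is
$$\Omega_n =_{df} f(h_n(\rho^\infty)) = \frac{1}{k_n} \sum_{i,j} (e^n_{ij})^\infty \otimes \epsilon_{ij}.$$
It commutes with $W \otimes 1$. Hence $T_n =_{df} (W \otimes 1) \Omega_n + 1 - \Omega_n$ is an isometry with $1 - T_n T_n^* = (c \otimes 1) \Omega_n$. The value of $\Tr \otimes \Tr_{k_n}$ on this projection is $\Tr(c p_n)/k_n$. So $\pi(T_n)$ is unitary, and $k_n \Ind(T_n) = -\Tr(c p_n)$.

The operator
$$T'_n =_{df} (\widetilde{W} \otimes 1) f(h_n(U)) + 1 - f(h_n(U)) \in M_2 \otimes \M_{k_n}$$
is a lift of $(\alpha \otimes \id)(\pi(T_n))$. Let $A_n =_{df} 1_{[0,1/2]}(T_n'^* T'_n)$ and $B_n =_{df} 1_{[0,1/2]}(T'_n T_n'^*)$. These are finite projections. By (\ref{equ:IndexFormula}) and the additivity of $\alpha_*$,
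$$\mu_n(B_n) - \mu_n(A_n) = -k_n \Ind(T'_n) = \alpha_*(\Tr(c p_n)).$$

The class of $\{ T'_n \}$ in $\Q$ is $T' = \Lambda(W) + 1 - F$. Since $\Lambda$ is a *-homomorphism, $T'^* T' = 1$ and $T' T'^* = 1 - \Lambda(c)$. By Lemma \ref{lem:IdealI} (2), the sequence $\{ A_n \}$ represents $0$ and $\{ B_n \}$ represents $\Lambda(c)$. So $\mu_n(A_n) \rightarrow 0$, and $\mu_n(B_n) - \mu_n(R_n) \rightarrow 0$ by Lemma \ref{lem:IdealI} (3).
\end{proof}

\begin{thm} \label{thm:Scaling}
Let $\alpha : \C(M_1) \rightarrow \C(M_2)$ be a unital *-homomorphism. Then there is a constant $\lambda(\alpha) \geq 0$ such that $\alpha_*(t) = \lambda(\alpha) t$ for all $t \in \R$. Hence, for every loop $\{ e_t \}$ of projections in $\C(M_1)$,
$$Sf(\{ \alpha(e_t) \}) = \lambda(\alpha) \, Sf(\{ e_t \}).$$
If $\alpha$ is an isomorphism, then $\lambda(\alpha) > 0$.
\end{thm}

\begin{proof}
Let $t \in [0,1]$. Each $C p_n$ is a $II_1$ factor, so there is a projection $c \in C$ with $\Tr(c p_n) = t$ for all $n$. By Lemma \ref{lem:IndexComputation}, $\alpha_*(t) = \lim_n \mu_n(R_n) \geq 0$. An additive function which is nonnegative on $[0,1]$ is monotone, and hence linear. The formula for spectral flow follows from (\ref{equ:SFNatural}). If $\alpha$ is an isomorphism, then $\alpha_*$ is injective, so $\lambda(\alpha) \neq 0$.
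\end{proof}

\subsection{Transport of finite projections}

\begin{thm} \label{thm:Transport}
Suppose that $\lambda =_{df} \lambda(\alpha) > 0$. Then there are projections $q_n \in M_2$ of trace $\lambda$ such that
$$\Tr(q_n y) - \lambda \Tr(p_n x) \rightarrow 0$$
whenever $x \in M_1$ and $y \in M_2$ satisfy $\alpha(\pi(x)) = \pi(y)$.
\end{thm}

\begin{proof}
Let $\{ R_n \}$ be a sequence of projections which represents $R =_{df} \Lambda(P) \leq F$. By Lemma \ref{lem:IndexComputation}, $t_n =_{df} \mu_n(R_n) \rightarrow \lambda$. After changing finitely many terms, we may assume that all $R_n$ are finite and nonzero. Let $z_n =_{df} k_n (\id \otimes \Tr_{k_n})(R_n) \in M_2$.

Fix a free ultrafilter $\omega$ on $\N$. By Lemma \ref{lem:IdealI} (4), the formula
$$\Psi(\{ X_n \}) =_{df} \lambda^{-1} \lim_{n \rightarrow \omega} \mu_n(R_n X_n)$$
defines a state on $\Q$, and $\Psi(R) = 1$. For $y \in M_2$, we have $\Psi(y) = \lambda^{-1} \lim_\omega \Tr(z_n y)$. Since $R \in \J^\perp$, the state $\Psi$ vanishes on $\K_{M_2}$. Hence $\phi(x) =_{df} \Psi(\widetilde{x})$ defines a state on $M_1$.

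\vspace{1ex}
\noindent \emph{Claim:} $\phi(x) = \lim_\omega \Tr(p_n x)$ for all $x \in M_1$.

\vspace{1ex}
\noindent \emph{Proof of Claim:} First let $c \in C$ be a projection, and let $\{ R^c_n \}$ be projections representing $\Lambda(c) = \widetilde{c} R$. By Lemma \ref{lem:IndexComputation} and Theorem \ref{thm:Scaling}, $\mu_n(R^c_n) - \lambda \Tr(c p_n) \rightarrow 0$. Since $\Lambda(c) \leq R$, the sequence $\{ (R_n - 1) R^c_n \}$ lies in $\I$. So $\mu_n(R_n R^c_n) - \mu_n(R^c_n) \rightarrow 0$ by Lemma \ref{lem:IdealI} (4). It follows that
$$\phi(c) = \Psi(\Lambda(c)) = \lim_{n \rightarrow \omega} \Tr(p_n c).$$
The projections span a norm-dense subspace of $C$, so the Claim holds on $C$. In particular, $\phi(P) = 1$.

Next, Proposition \ref{prop:KazhdanLift} (2) gives $U_s R = \overline{\sigma}(s)^* R$. As $\overline{\sigma}(s)$ commutes with $M_2$, for all $x \in M_1$ and $s \in S$,
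$$\phi(\rho^\infty(s)^* x \rho^\infty(s)) = \Psi(R U_s^* \widetilde{x} U_s R) = \Psi(R \, \overline{\sigma}(s) \, \widetilde{x} \, \overline{\sigma}(s)^* R) = \phi(x).$$
Thus Lemma \ref{lem:InvariantStates} applies to the restriction of $\phi$ to $P M_1 P$. Since $p_n \in C$,
$$\phi(x) = \phi(PxP) = \phi(\E(PxP)) = \lim_{n \rightarrow \omega} \Tr(p_n \E(PxP)) = \lim_{n \rightarrow \omega} \Tr(p_n x).$$
\noindent \emph{End of proof of Claim.}

\vspace{1ex}
Since $\omega$ was arbitrary, $\Tr(z_n y) - \lambda \Tr(p_n x) \rightarrow 0$ whenever $\alpha(\pi(x)) = \pi(y)$. It remains to replace the $z_n$ by projections.

Since $hR = R$, we have $\Psi(h) = 1$ for every $\omega$. So $\mu_n(R_n h_n(U)) = (1 - \delta_n) t_n$, where $\delta_n \geq 0$ and $\delta_n \rightarrow 0$. For large $n$, apply Lemma \ref{lem:MainEstimate} with $I = \{ n \}$. We can choose a projection $r_n \in M_2$ of trace $t_n$ which dominates the support of $z_n$, and then
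$$\| z_n^{1/2} - r_n \|_2^2 = 2 t_n - 2 \Tr(z_n^{1/2}) \leq 4 \delta_n t_n / \kappa \rightarrow 0 .$$
Hence $\| z_n - r_n \|_1 \leq 2 t_n^{1/2} \| z_n^{1/2} - r_n \|_2 \rightarrow 0$. Let $q_n$ be a projection of trace $\lambda$ with either $q_n \leq r_n$ or $q_n \geq r_n$. Then $\| q_n - z_n \|_1 \rightarrow 0$, as required.
\end{proof}

\section{The Reconstruction Theorem and its functorial properties} \label{sec:Reconstruction}

\subsection{An isomorphism of sequence algebras} \label{subsect:SequenceIso}

Let $\alpha : \C(M_1) \rightarrow \C(M_2)$ be a *-isomorphism. \textbf{In this subsection, we rescale the trace of $M_2$ so that $\lambda(\alpha) = 1$.} This is possible by Theorem \ref{thm:Scaling}.

Fix projections $p \in M_1$ and $q \in M_2$ of trace one, and let $N_1 =_{df} p M_1 p$ and $N_2 =_{df} q M_2 q$. Choose a frame $v$ over $p$ such that $1 - \sum_n v_n v_n^*$ is infinite. Apply Theorem \ref{thm:Transport} to $p_n =_{df} v_n v_n^*$, obtaining projections $q_n$ of trace one. Taking $x = 0$ in that theorem, we see that $\Tr(q_n e) \rightarrow 0$ for every finite projection $e \in M_2$. So Lemma \ref{lem:Extraction} applies to any sequence of partial isometries from $q$ onto $q_n$.

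Hence, after passing to a subsequence and changing the $q_n$ by a $\| \cdot \|_1$-null sequence, we may assume that $q_n = w_n w_n^*$ for a frame $w$ over $q$. We still have
\begin{equation} \label{equ:Matched}
\Tr(q_n y) - \Tr(p_n x) \rightarrow 0 \quad \makebox{whenever } \alpha(\pi(x)) = \pi(y).
\end{equation}
From now on we use only (\ref{equ:Matched}), which is symmetric in $\alpha$ and $\alpha^{-1}$.

\begin{lem} \label{lem:Normalizer}
Let $\gamma$ be a permutation of $\N$. Let $s \in M_1$ satisfy $s p_n s^* = p_{\gamma(n)}$ for all $n$, and let $t \in M_2$ be a contraction with $\pi(t) = \alpha(\pi(s))$. Then
$$\| q_{\gamma(n)} t q_n \|_2 \rightarrow 1 \quad \makebox{and} \quad \| (1 - q_{\gamma(n)}) t q_n \|_2 \rightarrow 0 .$$
\end{lem}

\begin{proof}
For $Y \subseteq \N$, put $q_Y =_{df} \sum_{m \in Y} q_m$ and $\nu_n(Y) =_{df} \Tr(q_n t^* q_Y t)$. Each $\nu_n$ is a positive measure on $\N$ of mass at most one. Given $Y$, use the surjectivity of $\alpha$ to choose $x \in M_1$ with $\alpha(\pi(x)) = \pi(q_Y)$. Applying (\ref{equ:Matched}) twice, we get
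$$\nu_n(Y) = \Tr(p_n s^* x s) + o(1) = \Tr(p_{\gamma(n)} x) + o(1) = \Tr(q_{\gamma(n)} q_Y) + o(1).$$
So the difference between $\nu_n$ and the point mass at $\gamma(n)$ tends to zero weakly in $l_1(\N)$. By Schur's theorem, it tends to zero in norm. In particular, $\| q_{\gamma(n)} t q_n \|_2^2 = \nu_n(\{ \gamma(n) \}) \rightarrow 1$. The second assertion follows because $\| t q_n \|_2 \leq 1$.
\end{proof}

\begin{prop} \label{prop:Theta}
There is a *-isomorphism $\Theta : (N_1)_\infty \rightarrow (N_2)_\infty$ such that $E_w \circ \alpha = \Theta \circ E_v$. If $\Theta(\{ a_n \}) = \{ b_n \}$, then $\| a_n \|_2 - \| b_n \|_2 \rightarrow 0$.
\end{prop}

\begin{proof}
For $a = \{ a_n \} \in l_\infty(N_1)$, let $D_v(a) =_{df} \sum_n v_n a_n v_n^*$. Define $D_w$ in the same way. Let $y$ be a lift of $\alpha(\pi(D_v(a)))$, and put $b_n =_{df} w_n^* y w_n$. Then
\begin{equation} \label{equ:BlockDiagonal}
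\| y w_n - w_n b_n \|_2 = \| (1 - q_n) y q_n \|_2 \rightarrow 0 .
\end{equation}
Indeed, by (\ref{equ:FrameEscapes}) this does not depend on the lift. For unitary $a$ it is Lemma \ref{lem:Normalizer} with $\gamma = \id$, and the general case follows by linearity.

By (\ref{equ:BlockDiagonal}), the map $E_w \circ \alpha \circ \pi \circ D_v : a \mapsto b$ is a *-homomorphism. By (\ref{equ:BlockDiagonal}), and by (\ref{equ:Matched}) applied to $y^* y$, we have $\| a_n \|_2 - \| b_n \|_2 \rightarrow 0$. So this map induces a *-homomorphism $\Theta : (N_1)_\infty \rightarrow (N_2)_\infty$. In the same way, $\alpha^{-1}$ induces $\Theta' : (N_2)_\infty \rightarrow (N_1)_\infty$.

With $a$, $y$ and $b$ as above, let $x$ be a lift of $\alpha^{-1}(\pi(D_w(b)))$. By (\ref{equ:BlockDiagonal}), $\| (y - D_w(b)) q_n \|_2 \rightarrow 0$. Applying (\ref{equ:Matched}) to $|y - D_w(b)|^2$ gives $\| (D_v(a) - x) p_n \|_2 \rightarrow 0$. Thus $\Theta'(b) = a$. So $\Theta' \circ \Theta = \id$, and by symmetry $\Theta \circ \Theta' = \id$.

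Finally, every element of $M_1$ has the form $D_v(a) + x_0$, where $v_n^* x_0 v_n = 0$ for all $n$. It remains to show that $E_w(\alpha(\pi(x_0))) = 0$ for such an $x_0$. Let $y_0$ be a lift of $\alpha(\pi(x_0))$. For arbitrary $a$, with $y$ and $b$ as above, (\ref{equ:BlockDiagonal}) and (\ref{equ:Matched}) give
$$\Tr(w_n^* y_0 w_n b_n) = \Tr(q_n y_0 y) + o(1) = \Tr(p_n x_0 D_v(a)) + o(1) = o(1).$$
Since $\Theta$ is surjective, we can arrange that $\| b_n - w_n^* y_0^* w_n \|_2 \rightarrow 0$. Hence $\| w_n^* y_0 w_n \|_2 \rightarrow 0$.
\end{proof}

In view of \cite{FHS}, one cannot expect an arbitrary isomorphism of sequence algebras to yield $N_1 \cong N_2$. The extra information here is that permutations of the frame are implemented inside $M_1$.

\begin{prop} \label{prop:Constants}
There are a unital *-homomorphism $\phi : N_1 \rightarrow N_2$ and a unitary $u \in (N_2)_\infty$ such that $\Theta(a) = u \phi(a) u^*$ for all $a \in N_1$.
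\end{prop}

\begin{proof}
For $a \in N_1$, viewed as a constant sequence, choose a lift $y_a$ of $\alpha(\pi(D_v(a)))$ with $\| y_a \| \leq \| a \|$. Put $\phi_n(a) =_{df} w_n^* y_a w_n$, so that $\Theta(a) = \{ \phi_n(a) \}$.

Let $\gamma$ be a permutation of $\N$. The partial isometry $s =_{df} \sum_n v_{\gamma(n)} v_n^*$ commutes with $D_v(a)$ for all $a \in N_1$. Let $t$ be a contractive lift of $\alpha(\pi(s))$, so that $y_a t - t y_a \in \K_{M_2}$. By Lemma \ref{lem:Normalizer}, there are unitaries $u_n \in N_2$ with $\| t w_n - w_{\gamma(n)} u_n \|_2 \rightarrow 0$. By (\ref{equ:BlockDiagonal}) and (\ref{equ:FrameEscapes}), up to errors which tend to zero in $\| \cdot \|_2$,
$$w_{\gamma(n)} \phi_{\gamma(n)}(a) u_n \approx y_a t w_n \approx t y_a w_n \approx w_{\gamma(n)} u_n \phi_n(a).$$
Therefore
\begin{equation} \label{equ:Reindex}
\| \phi_{\gamma(n)}(a) - u_n \phi_n(a) u_n^* \|_2 \rightarrow 0 \quad \makebox{for all } a \in N_1 .
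\end{equation}

We now argue as in \cite{Gabe}. Let $\{ a_i \}$ be a $\| \cdot \|_2$-dense sequence in the unit ball of $N_1$. For maps $\psi, \psi' : N_1 \rightarrow N_2$ which preserve unit balls, put
$$d(\psi, \psi') =_{df} \sum_i 2^{-i} \| \psi(a_i) - \psi'(a_i) \|_2, \qquad d_U(\psi, \psi') =_{df} \inf_{u \in U(N_2)} d(\psi, \Ad u \circ \psi').$$
Both are pseudometrics. The sequence $\{ \phi_n \}$ is $d_U$-Cauchy. For otherwise there would be $\epsilon > 0$ and indices $n_1 < m_1 < n_2 < m_2 < \cdots$ with $d_U(\phi_{n_j}, \phi_{m_j}) \geq \epsilon$. The permutation which exchanges $n_j$ and $m_j$ for every $j$ would then contradict (\ref{equ:Reindex}).

So there are a subsequence $\{ \phi_{n_j} \}$ and unitaries $u'_j \in N_2$ such that the maps $\Ad u'_j \circ \phi_{n_j}$ form a $d$-Cauchy sequence. By Proposition \ref{prop:Theta}, $\| \phi_n(a) - \phi_n(a') \|_2 \rightarrow \| a - a' \|_2$ for all $a, a' \in N_1$. Since the unit ball of $N_2$ is $\| \cdot \|_2$-complete, it follows that
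$$\phi(a) =_{df} \lim_j u'_j \phi_{n_j}(a) u_j'^*$$
exists in $\| \cdot \|_2$ for every $a \in N_1$. As $\Theta$ is a unital *-homomorphism, so is $\phi$. Finally, $d_U(\phi_n, \phi) \rightarrow 0$, and this provides the unitary $u$.
\end{proof}

\begin{prop} \label{prop:ThetaFromIso}
There is a trace-preserving *-isomorphism $\theta : M_1 \rightarrow M_2$ with $\theta(p) = q$, and there is a frame $w'$ over $q$, such that for all $x \in \C(M_1)$ and $a \in N_1$,
\begin{equation} \label{equ:Limits}
E_v(x) = a \quad \makebox{if and only if} \quad E_{w'}(\alpha(x)) = \theta(a).
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:Constants} to both $\alpha$ and $\alpha^{-1}$. We get unital *-homomorphisms $\phi : N_1 \rightarrow N_2$ and $\psi : N_2 \rightarrow N_1$, and unitaries $u$ and $u'$, with $\Theta|_{N_1} = \Ad u \circ \phi$ and $\Theta^{-1}|_{N_2} = \Ad u' \circ \psi$. For $a \in N_1$,
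$$a = \Theta^{-1}(\Theta(a)) = \Ad\big(\Theta^{-1}(u) u'\big)\big(\psi(\phi(a))\big).$$
Hence $\psi \circ \phi$ is a pointwise $\| \cdot \|_2$-limit of inner automorphisms. By symmetry, so is $\phi \circ \psi$.

By Lemma \ref{lem:Intertwining}, there is a *-isomorphism $\theta_0 : N_1 \rightarrow N_2$ which is a pointwise limit of unitary conjugates of $\phi$. So there is a sequence $\{ u_n \}$ of unitaries in $N_2$ with $\Theta(a) = \{ u_n \theta_0(a) u_n^* \}$ for all $a \in N_1$. Put $w'_n =_{df} w_n u_n$. Identify $M_i$ with $N_i \overline{\otimes} \mathbb{B}(l_2)$ so that $N_i$ is the first diagonal corner, and put $\theta =_{df} \theta_0 \otimes \id$. Then (\ref{equ:Limits}) follows from Proposition \ref{prop:Theta}.
\end{proof}

\subsection{The Reconstruction Theorem}

We now return to arbitrary normalizations of the traces. A *-isomorphism $\theta : M_1 \rightarrow M_2$ maps $\K_{M_1}$ onto $\K_{M_2}$, and so induces a *-isomorphism $\overline{\theta} : \C(M_1) \rightarrow \C(M_2)$. Clearly $\Tr \circ \, \theta = \lambda(\overline{\theta}) \Tr$.

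\begin{thm}[Reconstruction Theorem] \label{thm:Reconstruction}
Let $M_1$ and $M_2$ be type $II_\infty$ factors with separable preduals, and let $\alpha : \C(M_1) \rightarrow \C(M_2)$ be a *-isomorphism.

Then there are a constant $\lambda > 0$ and a *-isomorphism $\theta : M_1 \rightarrow M_2$ such that
$$\Tr \circ \, \theta = \lambda \Tr \quad \makebox{and} \quad Sf(\{ \alpha(e_t) \}) = \lambda \, Sf(\{ e_t \}) = Sf(\{ \overline{\theta}(e_t) \})$$
for every loop $\{ e_t \}$ of projections in $\C(M_1)$. In particular, $\C(M_1) \cong \C(M_2)$ if and only if $M_1 \cong M_2$.
\end{thm}

\begin{proof}
Take $\lambda = \lambda(\alpha)$ from Theorem \ref{thm:Scaling}. Take $\theta$ from Proposition \ref{prop:ThetaFromIso}, where $M_2$ carries the trace $\lambda^{-1} \Tr$.
\end{proof}

Recall that the \emph{fundamental group} $\mathcal{F}(N)$ of a $II_1$ factor $N$ is the group of constants by which automorphisms of $N \overline{\otimes} \mathbb{B}(l_2)$ multiply the trace. The next result is now immediate.

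\begin{cor} \label{cor:Fundamental}
Let $N$ be a $II_1$ factor with separable predual, and let $M =_{df} N \overline{\otimes} \mathbb{B}(l_2)$. An automorphism of the group $K_1(\C(M)) = \R$ is induced by an automorphism of $\C(M)$ if and only if it is multiplication by an element of $\mathcal{F}(N)$.
\end{cor}

\begin{ex}
By \cite{PopaBetti}, the factor $N = L(\mathbb{Z}^2 \rtimes SL_2(\mathbb{Z}))$ has trivial fundamental group. So every automorphism of its Calkin algebra $\C(N \overline{\otimes} \mathbb{B}(l_2))$ preserves the real-valued index and spectral flow exactly. By \cite{PopaMalleable}, every countable subgroup of $(0, \infty)$ is the fundamental group of a $II_1$ factor with separable predual. Hence every such subgroup occurs as the group of rescalings of spectral flow by the automorphisms of some $\C(M)$.
\end{ex}

\subsection{Functoriality}

Theorem \ref{thm:Reconstruction} does not assert that $\alpha$ and $\overline{\theta}$ differ by an inner automorphism. For $\mathbb{B}(l_2)$, that assertion is independent of the usual axioms (\cite{PW}, \cite{FarahInner}). Nevertheless, there is a canonical relation between $\alpha$ and $\theta$.

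\begin{df} \label{df:Companion}
Let $p \in M$ be a nonzero finite projection, and let $x = (x_1, \dots, x_r)$ be a finite tuple in $\C(M)$. We let $\Lim_p(x)$ be the set of tuples $a$ in $pMp$ for which there is a frame $v$ over $p$ with $E_v(x_i) = a_i$ for all $i$.

A \emph{companion} of a *-isomorphism $\alpha : \C(M_1) \rightarrow \C(M_2)$ is a *-isomorphism $\theta : M_1 \rightarrow M_2$ such that $\Tr \circ \, \theta = \lambda(\alpha) \Tr$ and
$$\theta(\Lim_p(x)) = \Lim_{\theta(p)}(\alpha(x)) \quad \makebox{for all } p \makebox{ and } x .$$
\end{df}

Companions are compatible with composition and inverses, and $\theta$ is always a companion of $\overline{\theta}$. Let $\overline{\Inn}(M)$ be the closure of the inner automorphisms of $M$ in the topology of pointwise norm convergence on the predual.

We will use the following result of Connes (\cite{Connes} Theorem 3.1). Let $\beta$ be an automorphism of a $II_1$ factor $N$ with separable predual. Suppose that for all unitaries $u_1, \dots, u_r \in N$ and all $\epsilon > 0$, there is a unit vector $\xi \in L^2(N)$ with $\| \beta(u_i) \xi - \xi u_i \|_2 \leq \epsilon$ for all $i$. Then $\beta$ is approximately inner.

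\begin{thm} \label{thm:Companion}
Every *-isomorphism $\alpha : \C(M_1) \rightarrow \C(M_2)$ has a companion, and any two companions differ by an element of $\overline{\Inn}(M_1)$.
\end{thm}

\begin{proof}
\emph{Existence:} Take $p$, $v$, $w'$ and $\theta$ from Proposition \ref{prop:ThetaFromIso}. Let $v'$ be a frame over any nonzero finite projection $p' \in M_1$. Choose partial isometries $c_1, \dots, c_k \in M_1$ with $c_i^* c_i \leq p$ and $\sum_i c_i c_i^* = p'$. Let $s_i =_{df} \sum_n v'_n c_i v_n^*$, let $t_i$ be a lift of $\alpha(\pi(s_i))$, and put
$$y_n =_{df} \sum_i t_i w'_n \theta(c_i)^* \in M_2 \theta(p').$$
Suppose that $E_{v'}(x) = a \in p' M_1 p'$, and let $y$ be a lift of $\alpha(x)$. Then $E_v(\pi(s_i)^* x \pi(s_j)) = c_i^* a c_j$ for all $i, j$. By (\ref{equ:Limits}), in $\| \cdot \|_2$,
$$y_n^* y y_n \rightarrow \sum_{i,j} \theta(c_i c_i^* a c_j c_j^*) = \theta(a).$$
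In particular, $y_n^* y_n \rightarrow \theta(p')$. Also, $\| e y_n \|_2 \rightarrow 0$ for every finite projection $e$, by (\ref{equ:FrameEscapes}). So Lemma \ref{lem:Extraction} turns a subsequence of $\{ y_n \}$ into a frame over $\theta(p')$, which does not depend on $x$. This proves that $\theta(\Lim_{p'}(x)) \subseteq \Lim_{\theta(p')}(\alpha(x))$ for every tuple $x$. The reverse inclusion follows by symmetry.

\emph{Uniqueness:} It suffices to show that a companion $\theta$ of the identity of $\C(M)$ is approximately inner. Inner automorphisms of $M$ are companions of the identity, as one sees by replacing a frame $\{ v_n \}$ with $\{ v_n u^* \}$. Since $\theta$ preserves the trace, we may therefore assume that $\theta(p) = p$ for some projection $p$ of trace one. Let $N =_{df} pMp$, and let $v$ be a frame over $p$ with $\sum_n v_n v_n^* = 1$.

Let $u_1, \dots, u_r \in N$ be unitaries, let $\epsilon > 0$, and put $x_i =_{df} \sum_n v_n u_i v_n^*$. The tuple $(u_i)$ lies in $\Lim_p((\pi(x_i)))$, and hence so does $(\theta(u_i))$. So there is a partial isometry $w \in M$ with $w^* w = p$ and
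$$\sum_i \| x_i w - w \theta(u_i) \|_2^2 = \sum_i \big( 2 - 2 \operatorname{Re} \Tr(\theta(u_i)^* w^* x_i w) \big) < \epsilon^2 .$$
Put $\xi_n =_{df} w^* v_n \in N$. Then $\sum_n \| \xi_n \|_2^2 = 1$, and the left hand side above equals $\sum_{n,i} \| \theta(u_i) \xi_n - \xi_n u_i \|_2^2$. Thus some $\xi_n$, after normalization, satisfies the hypothesis of Connes' theorem. So $\theta|_N$ is approximately inner. Up to an inner automorphism, $\theta = \theta|_N \otimes \id$, and so $\theta \in \overline{\Inn}(M)$.
\end{proof}

\begin{cor}
Taking companions defines a group homomorphism
$$\Out(\C(M)) \rightarrow \Aut(M) / \overline{\Inn}(M),$$
whose composition with the natural map $\Aut(M) \rightarrow \Out(\C(M))$ is the quotient map. If $M$ is full, i.e., if $\Inn(M)$ is closed, then $\Out(M)$ is a retract of $\Out(\C(M))$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:Companion}, we need only check that $\id_M$ is a companion of $\Ad \pi(t)$ whenever $\pi(t)$ is unitary. This follows by applying Lemma \ref{lem:Extraction} to $\{ t v_n \}$ and to $\{ t^* v_n \}$, for each frame $v$.
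\end{proof}

\subsection{Corona algebras of stable C*-algebras}

The algebras $\C(M)$ occur as simple quotients of the corona algebras in \cite{NSW}. Let $A$ be a unital, separable, simple, infinite dimensional C*-algebra. Let $\B =_{df} A \otimes \K$, with multiplier algebra $\Mul(\B)$ and corona algebra $\Mul(\B)/\B$. For an extreme tracial state $\tau$ of $A$, with GNS representation $\pi_\tau$, let
$$M_\tau =_{df} \pi_\tau(A)'' \, \overline{\otimes} \, \mathbb{B}(l_2).$$
This is a type $II_\infty$ factor with separable predual, which we equip with the trace extending $\tau$. It contains $\Mul(\B)$, and $\B \subseteq \K_{M_\tau}$.

\begin{lem} \label{lem:CoronaSurjects}
The natural map $\Mul(\B)/\B \rightarrow \C(M_\tau)$ is surjective.
\end{lem}

\begin{proof}
Let $x \in M_\tau$ be a self-adjoint contraction, and let $e_n =_{df} 1 \otimes \sum_{i \leq n} \epsilon_{ii} \in \B$. Choose $0 = n_0 < n_1 < \cdots$ with $\| (1 - e_{n_{j+1}}) x e_{n_j} \|_2 < 2^{-j}$, and put $f_j =_{df} e_{n_j} - e_{n_{j-1}}$. For $|i - j| \leq 1$, Kaplansky's density theorem gives a contraction $y_{ij} \in f_i \B f_j$ with $\| y_{ij} - f_i x f_j \|_2 < 2^{-j}$. The sum $y =_{df} \sum_{|i-j| \leq 1} y_{ij}$ converges strictly in $\Mul(\B)$, and $\| x - y \|_2 < \infty$. Hence $x - y \in \K_{M_\tau}$.
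\end{proof}

Suppose, in addition, that $A$ has strict comparison of positive elements with respect to its tracial states, and that the set of extreme tracial states is finite and nonempty. R{\o}rdam showed that the maximal ideals of $\Mul(\B)$ are then in bijection with the extreme tracial states (\cite{Rordam} Theorem 4.4). The ideal corresponding to $\tau$ is the closed ideal $I_\tau$ generated by the positive multipliers of finite $\tau$-trace.

\begin{thm} \label{thm:Corona}
Let $A_1$ and $A_2$ be unital, separable, simple, infinite dimensional C*-algebras with strict comparison of positive elements, each having a finite nonempty set of extreme tracial states. Let $\B_i =_{df} A_i \otimes \K$, and let $\alpha : \Mul(\B_1)/\B_1 \rightarrow \Mul(\B_2)/\B_2$ be a *-isomorphism. Let $\alpha_* : K_0(\B_1) \rightarrow K_0(\B_2)$ be the map induced through the index isomorphisms.

Then there are a bijection $\tau \mapsto \tau'$ between the extreme tracial states of $A_1$ and $A_2$, and constants $\lambda_\tau > 0$, such that
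$$M_\tau \cong M_{\tau'} \quad \makebox{and} \quad \tau'_* \circ \alpha_* = \lambda_\tau \, \tau_* .$$
\end{thm}

\begin{proof}
The kernel of $\Mul(\B_i) \rightarrow \C(M_\tau)$ is a proper ideal containing $I_\tau$, so it equals $I_\tau$. By Lemma \ref{lem:CoronaSurjects}, $\Mul(\B_i)/I_\tau \cong \C(M_\tau)$. Since $\alpha$ carries maximal ideals to maximal ideals, it induces a bijection $\tau \mapsto \tau'$ and *-isomorphisms $\C(M_\tau) \rightarrow \C(M_{\tau'})$. By naturality of the index map, the quotient map $\Mul(\B_i)/\B_i \rightarrow \C(M_\tau)$ induces $\tau_* : K_0(\B_i) \rightarrow \R$ on $K_1$. Now apply Theorems \ref{thm:Scaling} and \ref{thm:Reconstruction}.
\end{proof}

Thus, for these algebras, each real-valued spectral flow of loops obtained by pairing the $K_0$-valued spectral flow of \cite{NSW} with an extreme trace is determined by the corona algebra, up to a positive constant.

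\section{Appendix: Some elementary computations}

\subsection{The ideal $\I$}

\begin{lem} \label{lem:IdealI}
With the notation of Definition \ref{df:SequenceAlgebra}, the following statements hold:
\begin{enumerate}
\item $\I$ is a closed two-sided ideal.
\item If a bounded sequence $\{ X_n \}$ of positive elements represents a projection $X \in \Q$, then $\{ 1_{[0,1/2]}(X_n) \}$ represents $1 - X$. In particular, every projection in $\Q$ is represented by a sequence of projections.
\item If two sequences of projections $\{ R_n \}$ and $\{ R'_n \}$ represent the same element of $\Q$, and each $R'_n$ is finite, then $\mu_n(R_n) - \mu_n(R'_n) \rightarrow 0$.
\item If $\{ R_n \}$ is a sequence of projections with $\limsup_n \mu_n(R_n) < \infty$, and $\{ X_n \} \in \I$, then $\mu_n(R_n X_n) \rightarrow 0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The bounded sequences $\{ Y_n \}$ whose right support projections $r(Y_n)$ satisfy $\mu_n(r(Y_n)) \rightarrow 0$ form a two-sided ideal $\I_0$. Cutting down by spectral projections shows that $\I \subseteq \overline{\I_0}$. Conversely, if $\| X_n - Y_n \| \leq \epsilon$, then $1_{(\epsilon, \infty)}(|X_n|) \wedge (1 - r(Y_n)) = 0$. So $1_{(\epsilon, \infty)}(|X_n|)$ is subequivalent to $r(Y_n)$. Hence $\I = \overline{\I_0}$.

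(2) Choose continuous functions with $g_1 \leq 1_{[0,1/2]} \leq g_2$ on $[0, \infty)$, such that $g_i(0) = 1$ and $g_i(1) = 0$. The class in question lies between $g_1(X)$ and $g_2(X)$, which both equal $1 - X$.

(3) Let $D_n =_{df} 1_{(1/2, \infty)}(|R_n - R'_n|)$, so that $\mu_n(D_n) \rightarrow 0$. Then $R_n \wedge (1 - R'_n) \wedge (1 - D_n) = 0$. Hence $\mu_n(R_n) \leq \mu_n(R'_n) + \mu_n(D_n)$. The same holds with $R_n$ and $R'_n$ exchanged.

(4) Let $\epsilon > 0$ and $D_n =_{df} 1_{(\epsilon, \infty)}(|X_n|)$. Writing $X_n = X_n(1 - D_n) + X_n D_n$, we get $|\mu_n(R_n X_n)| \leq \epsilon \, \mu_n(R_n) + \| X_n \| \, \mu_n(D_n)$.
\end{proof}

\subsection{Two approximation arguments in the trace norm}

\begin{lem} \label{lem:Extraction}
Let $p \in M$ be a nonzero finite projection, and let $\{ y_n \}$ be a bounded sequence in $Mp$. Suppose that $\| y_n^* y_n - p \|_2 \rightarrow 0$, and that $\| e y_n \|_2 \rightarrow 0$ for every finite projection $e \in M$.

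Then there are a subsequence $\{ y_{n_j} \}$ and a frame $\{ v_j \}$ over $p$ with $\| v_j - y_{n_j} \|_2 \rightarrow 0$.
\end{lem}

\begin{proof}
Suppose that $v_1, \dots, v_{j-1}$ have been chosen, and let $e$ be the sum of their range projections. Put $c_n =_{df} (1 - e) y_n$. Then $\| c_n - y_n \|_2 \rightarrow 0$, and $\| \, |c_n| - p \|_2 \leq \| c_n^* c_n - p \|_2 \rightarrow 0$. Since $1 - e$ is infinite, we can write $c_n = z_n |c_n|$ with $z_n^* z_n = p$ and $z_n z_n^* \leq 1 - e$. Then $\| z_n - y_n \|_2 \rightarrow 0$. Choose $n_j > n_{j-1}$ with $\| z_{n_j} - y_{n_j} \|_2 < 1/j$, and put $v_j =_{df} z_{n_j}$.
\end{proof}

The last lemma is a case of Elliott's intertwining argument (see \cite{ElliottTowards}).

\begin{lem} \label{lem:Intertwining}
Let $N_1$ and $N_2$ be $II_1$ factors with separable preduals, equipped with their tracial states. Let $\phi : N_1 \rightarrow N_2$ and $\psi : N_2 \rightarrow N_1$ be unital *-homomorphisms. Suppose that $\psi \circ \phi$ and $\phi \circ \psi$ are pointwise $\| \cdot \|_2$-limits of inner automorphisms.

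Then some sequence of unitary conjugates of $\phi$ converges pointwise in $\| \cdot \|_2$ to a *-isomorphism.
\end{lem}

\begin{proof}
By uniqueness of the trace, $\phi$ and $\psi$ are isometric for $\| \cdot \|_2$. Let $\{ a_i \}$ and $\{ b_i \}$ be $\| \cdot \|_2$-dense sequences in $N_1$ and $N_2$. Start with $\phi_1 = \phi$ and $X_1 = \{ a_1 \}$. By the hypothesis, we can alternately choose unitary conjugates $\psi_j$ of $\psi$ and $\phi_{j+1}$ of $\phi$ such that
$$\| \psi_j(\phi_j(a)) - a \|_2 < 2^{-j} \makebox{ for } a \in X_j, \qquad \| \phi_{j+1}(\psi_j(b)) - b \|_2 < 2^{-j} \makebox{ for } b \in Y_j .$$
Here $Y_j =_{df} \phi_j(X_j) \cup \{ b_1, \dots, b_j \}$ and $X_{j+1} =_{df} \psi_j(Y_j) \cup \{ a_1, \dots, a_{j+1} \}$. For $a \in X_j$,
$$\| \phi_{j+1}(a) - \phi_j(a) \|_2 \leq \| a - \psi_j(\phi_j(a)) \|_2 + \| \phi_{j+1}(\psi_j(\phi_j(a))) - \phi_j(a) \|_2 < 2^{1-j}.$$
Similarly, $\| \psi_{j+1}(b) - \psi_j(b) \|_2 < 2^{1-j}$ for $b \in Y_j$. So $\{ \phi_j \}$ and $\{ \psi_j \}$ converge pointwise in $\| \cdot \|_2$ to *-homomorphisms, and these are inverse to each other.
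\end{proof}

\end{document}
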